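\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mC}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lra}{\leftrightarrow}

\begin{document}

\title{Sharp Phase Transition for Percolation on Determinantal Point Processes, and a Sub-Poisson Process that Percolates Later than Poisson}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Determinantal point processes are the main examples of processes that cluster less than the Poisson process in the directionally convex ($dcx$) order. Their Boolean models are known to have a non-trivial percolation threshold. As the main result, we show that the transition is sharp: connection probabilities decay exponentially in the whole subcritical phase. With the intensity as parameter, this holds for every stationary determinantal process with a Hermitian kernel, in every dimension and with no assumption on the decay of the kernel. With the radius as parameter, it holds for the Ginibre process. The proofs rest on a variance inequality of Schramm--Steif type for determinantal processes.

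We also show that in high dimensions the Ginibre process has a strictly larger critical radius than the Poisson process of the same intensity. This disproves the conjecture of B{\l}aszczyszyn and Yogeshwaran that sub-Poisson processes percolate earlier than the Poisson process.
\end{abstract}

\section{Introduction}

Percolation of the Boolean model is well understood when its germs form a Poisson point process (p.p.). Nearly all the arguments use independence or positive association, and much less is known when the points repel each other.

\paragraph{Comparison of point processes and percolation}
B{\l}aszczyszyn and Yogeshwaran \cite{BY09} developed the $dcx$ order as a way of comparing the clustering of p.p. with equal mean measures. They proposed the Ginibre process as a candidate for being \emph{sub-Poisson}, that is, $dcx$ smaller than the Poisson p.p. All determinantal p.p. with Hermitian kernels are now known to be sub-Poisson (see \cite{LS19} and Lemma~\ref{lem:subP}). In \cite{BY13} the same authors proved that the critical radius $r_c$ of a stationary sub-Poisson p.p. is positive and finite. Ghosh, Krishnapur and Peres \cite{GKP} proved uniqueness of the infinite cluster for the Ginibre process. We take up two questions left by these works: what happens below the threshold, and how the threshold compares with the Poisson one.

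\paragraph{Sharp phase transitions}
A transition is sharp if connection probabilities decay exponentially at every subcritical value of the parameter. For independent percolation this is the theorem of Menshikov \cite{Men} and of Aizenman and Barsky \cite{AB}; see \cite{MR} for the Poisson Boolean model. Duminil-Copin, Raoufi and Tassion \cite{DRT} extended it to monotonic measures by means of the decision tree inequality of \cite{OSSS}. Their method has reached Poisson functionals \cite{LPY}, the Widom--Rowlinson model \cite{DeHo} and some Cox p.p. \cite{HJM}. Models with short-range dependence are treated in \cite{HM}. On the negatively dependent side, van den Berg and Don \cite{BD} proved a decision tree inequality for uniform subsets of fixed size.

For determinantal p.p., counting paths as in \cite{BY13} gives exponential decay at small radii. To our knowledge, sharpness was not known even for the planar Ginibre process. These processes are not positively associated and can have correlations of very long range. Negative association does not help directly either, because exploring a cluster reveals both points and empty regions, and these push the rest of the process in opposite directions. Theorems~\ref{thm:p} and~\ref{thm:r} establish sharpness. They cover the usual statistical models \cite{LMR} and the Ginibre model of a wireless network \cite{MS}.

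\paragraph{From Fourier levels to wave functions}
Schramm and Steif \cite{SS} showed that a function of independent bits has little Fourier weight at low levels if an algorithm can compute it while rarely reading any given bit. A Poisson version appears in \cite{LPY}. We need a substitute for the Fourier expansion. A determinantal p.p. has a density $|\Psi|^2$, where $\Psi$ belongs to a fixed subspace $H$ in each variable. We multiply $\Psi$ by the functional $f$, and decompose $f\Psi$ according to the number of variables in which it has left $H$. We then adapt the argument of \cite{SS} to this decomposition. The role of independence is taken by a strong ordering result, which extends a theorem of Lyons \cite{L03} to arbitrary antisymmetric wave functions.

\paragraph{Does less clustering help percolation?}
A Cox p.p. constructed in \cite{BY13} shows that $r_c$ is not monotone in the $dcx$ order. The authors therefore put forward a narrower conjecture: a homogeneous sub-Poisson p.p. has a smaller critical radius than the Poisson p.p. of the same intensity. The question is raised again in their survey \cite{BY15}. Theorem~\ref{thm:ex} shows that the conjecture fails for the Ginibre process itself in high dimensions.

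\paragraph{Plan of the article}
Section~\ref{sec:def} contains the definitions and the main results. The variance inequality is proved in Section~\ref{sec:var} and applied to percolation in Section~\ref{sec:sharp}. The counterexample is given in Section~\ref{sec:ex}, and open questions in Section~\ref{sec:concl}. The Appendix (Section~\ref{sec:app}) states the known results that we use.

\section{Definitions and the Main Results}\label{sec:def}

Let $\mE$ be a locally compact, second countable Hausdorff space with a Radon measure $\mu$. A \emph{configuration} $\eta$ is a counting measure that is finite on bounded Borel sets (bBs). We write $\eta|_S$ for its restriction to $S$ and $\varepsilon_x$ for a Dirac measure. An event is \emph{increasing} if it is preserved by adding points. The relation $\Phi_1\le_{dcx}\Phi_2$ means that
\[\sE f(\Phi_1(B_1),\dots,\Phi_1(B_n))\le \sE f(\Phi_2(B_1),\dots,\Phi_2(B_n))\]
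for all bBs $B_i$ and all $f$ that are supermodular and convex in each variable, whenever both sides are finite.

A p.p. $\Phi$ is \emph{determinantal} with kernel $K$ if its factorial moment measures have densities $\det[K(x_i,x_j)]$ with respect to the powers of $\mu$. Throughout, $K$ is a locally trace class self-adjoint operator on $L^2(\mE,\mu)$ with $0\le K\le1$. The independent thinning $\Phi_p$, with retention probability $p$, is determinantal with kernel $pK$. For even $d$, the \emph{Ginibre process} $\Phi_G$ on $\mR^d=\mC^{d/2}$ has the kernel
\[K(z,z')=\exp\bigl(\pi z\cdot\overline{z'}-\pi|z|^2/2-\pi|z'|^2/2\bigr)\]
with respect to Lebesgue measure. It is stationary and has intensity one.

The Boolean model $C(\Phi,r)$ is the union of the closed balls of radius $r$ centred at the points of $\Phi$. The critical radius $r_c(\Phi)$ is the infimum of those $r$ for which it has an unbounded component with positive probability.

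\begin{defn}
An \emph{$r$-chain} of a configuration $\eta$ on $\mR^d$ is a sequence $x_0,\dots,x_l$ in $\mR^d$, with $|x_i-x_{i-1}|\le2r$, whose inner points $x_1,\dots,x_{l-1}$ belong to $\eta$. We write $U\lra V$ if some $r$-chain starts in $U$ and ends in $V$. With $W_s=[-s,s]^d$, put
\[\theta_n(\Phi,r)=\sP(W_3\lra\partial W_n\text{ in }\Phi),\qquad \theta(\Phi,r)=\lim_{n\to\infty}\theta_n(\Phi,r).\]
We say that $(\Phi,r)$ has \emph{exponential decay} if $\theta_n(\Phi,r)\le Ce^{-cn}$ for some $c,C>0$ and all $n$.
\end{defn}

The sequence $\theta_n$ is non-increasing and equals $1$ for $0\le n\le3$. It bounds the probability that a component of $C(\Phi,r)$ meets both $W_3$ and $\partial W_n$. Call $\Phi$ \emph{periodic} if its law is invariant under translations by $\mZ^d$. In that case $\theta(\Phi,r)>0$ exactly when $C(\Phi,r)$ has an unbounded component with positive probability.

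\begin{thm}\label{thm:p}
Let $\Phi$ be a periodic determinantal p.p. on $\mR^d$, let $r>0$, and put $p_c=p_c(r)=\sup\{p\in[0,1]:\theta(\Phi_p,r)=0\}$.
\begin{enumerate}
\item If $p<p_c$, then $(\Phi_p,r)$ has exponential decay.
\item If $p>p_c$, then $\theta(\Phi_p,r)\ge(1-p_c)(p-p_c)^2/36^2$.
\end{enumerate}
\end{thm}

The reference measure $\mu$ is arbitrary. Taking counting measure on $\mZ^d$ and $r=1/2$ gives sharpness of site percolation for the thinnings of any stationary determinantal measure on the lattice.

\begin{cor}\label{cor:r}
Let $\Phi$ be a periodic determinantal p.p. For all but countably many $p\in(0,1)$, the pair $(\Phi_p,r)$ has exponential decay for every $r<r_c(\Phi_p)$.
\end{cor}

Exceptional values do occur, as critical Bernoulli site percolation on $\mZ^2$ shows. The Ginibre process needs no thinning.

\begin{thm}\label{thm:r}
Let $d\ge2$ be even and $r_c=r_c(\Phi_G)$.
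\begin{enumerate}
\item If $r<r_c$, then $(\Phi_G,r)$ has exponential decay.
\item If $r>r_c$, then $\theta(\Phi_G,r)\ge\min\{1/2,\,(r-r_c)^4/45^4\}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:ex}
Let $\Phi_{\rm Poi}$ be the Poisson p.p. of intensity one on $\mR^d$. For all sufficiently large even $d$,
\[\Phi_G\le_{dcx}\Phi_{\rm Poi}\qquad\text{and}\qquad r_c(\Phi_G)>r_c(\Phi_{\rm Poi}).\]
\end{thm}

We now state the inequality behind Theorems~\ref{thm:p} and~\ref{thm:r}.

\begin{defn}\label{def:expl}
Let $W\subset\mE$ be compact and let $f$ be a bounded measurable real function of $\eta|_W$. An \emph{exploration} of $f$ is a measurable map $J$ from configurations to a finite family of Borel subsets of $W$ such that
\begin{itemize}
\item if $\eta'$ agrees with $\eta$ on $J(\eta)$, then $J(\eta')=J(\eta)$ and $f(\eta')=f(\eta)$;
\item if $\eta\le\eta'$, then $J(\eta)\subset J(\eta')$.
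\end{itemize}
\end{defn}

\begin{thm}\label{thm:var}
Let $J_1,\dots,J_L$ be explorations of $f$ and let $\delta>0$.
\begin{enumerate}
\item Let $\Phi$ be determinantal with $\|K\|<1$. If $\frac1L\sum_t\sP(x\in J_t(\Phi))\le\delta$ for all $x$, then
\[\Var f(\Phi)\le3\sqrt{\frac{\delta}{1-\|K\|}}\ \sE\sum_{x\in\Phi}\bigl(f(\Phi)-f(\Phi-\varepsilon_x)\bigr)^2.\]
\item Suppose that $\frac1L\sum_t\sP(\dist(x,J_t(\Phi_G))\le1)\le\delta$ for all $x$. Suppose also that, for each $n$, the restriction of $f$ to $n$-point configurations is Lipschitz on $(\mR^d)^n$ and satisfies $|\nabla f|^2\le g$ almost everywhere, where $g$ is a bounded measurable function of $\eta|_W$. Then
\[\Var f(\Phi_G)\le\tfrac12\sqrt\delta\ \sE g(\Phi_G).\]
\end{enumerate}
\end{thm}

\section{Strong Ordering and the Variance Inequality}\label{sec:var}

Let $H$ be a closed subspace of $L^2(\mE,\mu)$ whose orthogonal projection $P$ is locally trace class. Let $\Phi^H$ be the determinantal p.p. with kernel $P$. We write $\bigwedge^jH$ for the antisymmetric functions in $H^{\otimes j}\subset L^2(\mE^j)$. A unit vector $w\in\bigwedge^jH$ defines a p.p. $\Phi^w$ of $j$ points with joint density $|w|^2$; it is empty if $j=0$. If $\dim H=j$, then $\bigwedge^jH$ is one-dimensional and $\Phi^w$ has the law of $\Phi^H$.

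\subsection{Strong Ordering of Wave Functions}

For wedge products $w$ the next proposition is due to Lyons \cite{L03} and, in the continuum, to Goldman \cite{Gol}. We need it for all $w$. The induction below is that of Feder and Mihail \cite{FM}, and the passage to the continuum follows \cite{Gol}.

\begin{prop}\label{prop:dom}
\begin{enumerate}
\item Let $w\in\bigwedge^jH$ be a unit vector. Then $\sP(\Phi^w\in A)\le\sP(\Phi^H\in A)$ for every increasing event $A$ that depends only on the restriction to a compact set.
\item Let $H_1\subset H_2\subset\cdots$ be finite-dimensional subspaces with dense union in $H$. The processes $\Phi^{H_n}$ can be coupled so that they increase to $\Phi^H$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Finite spaces.} Let $H\subset\mC^I$ with $I$ finite, and identify $I$ with the standard basis. For $T\subset I$, let $e_T$ be the wedge product of its elements. The law of $\Phi^w$ is $\nu_w(T)=|\langle w,e_T\rangle|^2$. Denote the law of $\Phi^H$ by $\nu_H$. We prove the first statement by induction on $|I|$.

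Call $e\in I$ free if $0<\|Pe\|<1$. If no element is free, then $H$ is spanned by a set $T_0\subset I$. In this case $\nu_H$ is concentrated on $T_0$ and $\nu_w$ on subsets of $T_0$, and we are done.

Otherwise, note that $|T|$ is constant under $\nu_H$. So the covariances of $\1_A$ with the indicators $\1[e\in T]$ sum to zero. They vanish if $e$ is not free. We can therefore choose a free $e$ whose covariance is non-negative.

Put $h=Pe/\|Pe\|$ and write $h=\|Pe\|e+h_0$, where $0\ne h_0\perp e$. Let $H'=H\cap e^\perp$ and $H''=H'\oplus\mC h_0$. Both are subspaces of $\mC^{I\setminus\{e\}}$, and $H=H'\oplus\mC h$. Hence, with $w_0,w_1$ in the exterior algebra of $H'$,
\[w=w_0+h\wedge w_1=(w_0+h_0\wedge w_1)+\|Pe\|\,e\wedge w_1 .\]
The bracket belongs to $\bigwedge^jH''$, and $q:=\nu_w(e\in T)=\|Pe\|^2\|w_1\|^2\le\|Pe\|^2$. Put $a_0=\nu_{H''}(A)$ and $a_1=\nu_{H'}\{T:T\cup\{e\}\in A\}$. The induction hypothesis gives
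\[\nu_w(A)\le(1-q)a_0+qa_1 .\]
Apply the same decomposition to the vector of top degree, for which $w_0=0$. It shows that $a_0$ and $a_1$ are the conditional probabilities of $A$ under $\nu_H$, given $e\notin T$ and given $e\in T$. By the choice of $e$ we have $a_1\ge a_0$. So the right-hand side can only increase when $q$ is replaced by $\|Pe\|^2=\nu_H(e\in T)$, and it then equals $\nu_H(A)$.

\emph{Finite-dimensional $H$.} Take a finite Borel partition $B_0,\dots,B_m$ of $\mE$. Let $I_i$ be an orthonormal basis of $\1_{B_i}H$ and let $I=\bigcup_iI_i$, so that $H\subset\operatorname{span}I$. For $T\subset I$, the function $e_T$ vanishes unless exactly $|T\cap I_i|$ of its variables lie in $B_i$, for every $i$. Hence $(\Phi^w(B_i))_i$ has the law of $(|T\cap I_i|)_i$ under $\nu_w$. By the finite case, the count vectors of $\Phi^w$ are stochastically smaller than those of $\Phi^H$. By Lemma~\ref{lem:RS} there is a coupling with $\Phi^w\le\Phi^H$.

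\emph{General $H$.} By the previous step the $\Phi^{H_n}$ have an increasing coupling. The factorial moment densities of the limit are the increasing limits of those of $\Phi^{H_n}$, so the limit is $\Phi^H$. This proves the second statement. Finally, $w$ is an $L^2$ limit of unit vectors $w_n\in\bigwedge^jH_n$. Then $\Phi^{w_n}\to\Phi^w$ in total variation, and
\[\sP(\Phi^{w_n}\in A)\le\sP(\Phi^{H_n}\in A)\le\sP(\Phi^H\in A).\qedhere\]
\end{proof}

\subsection{Levels of a Wave Function}

Put $Q=1-P$. A subscript $i$ on an operator means that it acts on the $i$th variable of a function in $L^2(\mE^n)$. The operator
\[N=Q_1+\dots+Q_n\]
is a sum of commuting projections. Its eigenspaces will play the role of Fourier levels.

For a Borel set $S\subset W$, let $Q^S$ be the projection onto $\{u\in H^\perp:u=0\text{ on }S\}$. We assume that a vector of $H^\perp$ which is small near $S$ is close to this space. Precisely, we assume that there are an increasing map $S\mapsto S^+$ of Borel sets and a bounded linear operator $\Gamma:H^\perp\to L^2(\mE;\mC^b)$, for some $b\ge1$, such that
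\begin{equation}\label{eq:loc}
\|u-Q^Su\|^2\le\int_{S^+}|\Gamma u|^2\,d\mu\qquad(u\in H^\perp,\ S\subset W).
\end{equation}
We also assume that $f$ has explorations $J_1,\dots,J_L$ with
\begin{equation}\label{eq:rev}
\frac1L\sum_t\sP\bigl(x\in J_t(\Phi^H)^+\bigr)\le\delta\qquad(x\in\mE).
\end{equation}
Fix a positive number $a\ge\delta\|\Gamma\|^2$.

\begin{prop}\label{prop:level}
Let $\Psi\in\bigwedge^nH$ and $F=f\Psi$. Let $F_k$ be the projection of $F$ on the eigenspace $\{N=k\}$. Then $\|F_k\|^2\le ka\|F\|^2$ for $1\le k\le n$.
\end{prop}

\begin{proof}
Assume $F_k\ne0$ and put $v=F_k/\|F_k\|$, an antisymmetric function. For each exploration $J$ we construct a projection $\Pi$ that kills $F$, and show that on average it nearly fixes $v$.

For a value $S$ of $J$, let $M_S$ be multiplication by $\1[J=S]$. Let $E_S$ be the projection onto the eigenspace $\{\sum_iQ_i^S=k\}$. A bounded function of $\eta|_S$ does not change when $x_i$ moves within $S^c$, and $Q^S=\1_{S^c}Q^S\1_{S^c}$. So multiplication by such a function commutes with every $Q_i^S$. By Definition~\ref{def:expl}, this applies to $\1[J=S]$ and to $f\1[J=S]$. The $M_S$ are mutually orthogonal projections, so
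\[\Pi=\sum_SM_SE_S\]
is an orthogonal projection. Moreover $\Pi F=\sum_SfM_SE_S\Psi=0$, because $Q_i^S\Psi=0$ and $k\ge1$. Consequently
\begin{equation}\label{eq:CS}
\|F_k\|^2=|\langle v-\Pi v,F\rangle|^2\le\bigl(1-\langle v,\Pi v\rangle\bigr)\|F\|^2 .
\end{equation}

Put $w=Q_1\cdots Q_kv$ and write its argument as $(x,\xi)\in\mE^k\times\mE^{n-k}$. Since $Nv=kv$ and $v$ is antisymmetric,
\begin{equation}\label{eq:w}
w\in\textstyle\bigwedge^kH^\perp\otimes\bigwedge^{n-k}H,\qquad\dbinom nk\|w\|^2=1 .
\end{equation}
All the projections $Q_i$, $Q_i^S$ commute, and $Q_i^S\le Q_i$. On $\{N=k\}$, at most $k$ of the $Q_i^S$ can therefore equal one, and so
\[E_Sv=\sum_{i_1<\dots<i_k}Q^S_{i_1}\cdots Q^S_{i_k}v.\]
By antisymmetry,
\[\langle v,\Pi v\rangle=\binom nk\sum_S\|M_SQ_1^S\cdots Q_k^Sw\|^2 .\]
The function $Q_1^S\cdots Q_k^Sw$ vanishes unless $x_1,\dots,x_k\notin S$. In that case the configurations $(x,\xi)$ and $\xi$ agree on $S$, so $J(x,\xi)=S$ if and only if $J(\xi)=S$. Thus
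\[\langle v,\Pi v\rangle=\binom nk\int\bigl\|Q_1^{J(\xi)}\cdots Q_k^{J(\xi)}w(\cdot,\xi)\bigr\|^2\,d\xi ,\]
where integrals are taken with respect to powers of $\mu$. Commuting projections satisfy $1-Q^S_1\cdots Q^S_k\le\sum_{i\le k}(1-Q_i^S)$. Using this, \eqref{eq:w} and then \eqref{eq:loc}, we get
\begin{align*}
1-\langle v,\Pi v\rangle&\le k\binom nk\int\bigl\|(1-Q_1^{J(\xi)})w(\cdot,\xi)\bigr\|^2\,d\xi\\
&\le k\binom nk\iint\1[x_1\in J(\xi)^+]\,|\Gamma_1w(x,\xi)|^2\,d\xi\,dx .
\end{align*}
By \eqref{eq:w}, for almost every $x$ each of the $b$ components of $\Gamma_1w(x,\cdot)$ lies in $\bigwedge^{n-k}H$. The event $\{\xi:x_1\in J(\xi)^+\}$ is increasing and depends only on $\xi|_W$. By Proposition~\ref{prop:dom}, the inner integral is at most
\[\sP\bigl(x_1\in J(\Phi^H)^+\bigr)\int|\Gamma_1w(x,\xi)|^2\,d\xi .\]
Now average over $J=J_1,\dots,J_L$. By \eqref{eq:rev} and \eqref{eq:w}, the average of $1-\langle v,\Pi v\rangle$ is at most $k\delta\binom nk\|\Gamma_1w\|^2\le ka$. The claim follows from \eqref{eq:CS}.
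\end{proof}

Choose increasing subspaces $H_n$ of dimension $n$ with dense union in $H$, and unit vectors $\Psi_n\in\bigwedge^nH_n$. (If $\dim H<\infty$, take $n=\dim H$ and ignore the limits.) Let $f^{(i)}$ be $f$ evaluated without the $i$th point. In the coupling of Proposition~\ref{prop:dom}, $\Phi^{H_n}$ and $\Phi^H$ eventually agree on $W$. Dominated convergence, with the bound $4\|f\|_\infty^2\Phi^H(W)$, gives
\begin{equation}\label{eq:Dn}
D_n:=\sum_{i=1}^n\|(f-f^{(i)})\Psi_n\|^2\longrightarrow\sE\sum_{x\in\Phi^H}\bigl(f(\Phi^H)-f(\Phi^H-\varepsilon_x)\bigr)^2<\infty .
\end{equation}

\begin{prop}\label{prop:energy}
$\displaystyle\Var f(\Phi^H)\le3\sqrt a\,\liminf_{n\to\infty}\sum_{i=1}^n\|Q_i(f\Psi_n)\|^2$.
\end{prop}

\begin{proof}
Let $F=(f-\sE f(\Phi^{H_n}))\Psi_n$. Then $\|F\|^2\to\Var f(\Phi^H)$, and
\[\mathcal E_n:=\sum_i\|Q_i(f\Psi_n)\|^2=\langle F,NF\rangle=\sum_kk\|F_k\|^2 .\]
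We first check that level zero is negligible. Let $P'$ be the projection onto $H\ominus H_n$. The projection of $F$ on $H_n^{\otimes n}$ vanishes, since $F$ is antisymmetric and orthogonal to $\Psi_n$. Hence $\|F_0\|^2\le\sum_i\|P_i'F\|^2$. Also $P_i'F=P_i'\bigl((f-f^{(i)})\Psi_n\bigr)$, and $f-f^{(i)}$ vanishes unless $x_i\in W$. Therefore
\[\|F_0\|^2\le\|P'\1_W\|^2D_n\le\tr(\1_WP'\1_W)\,D_n\to0 .\]
Let $m\ge1$ be the largest integer with $am(m-1)\le1$. Then $2am^2\ge am(m+1)>1$. Subtracting a constant from $f$ does not affect its explorations, so Proposition~\ref{prop:level} gives
\[\|F\|^2\le\|F_0\|^2+\sum_{k=1}^{m-1}ka\|F\|^2+\frac{\mathcal E_n}m\le o(1)+\tfrac12\|F\|^2+\sqrt{2a}\,\mathcal E_n .\]
Since $2\sqrt2<3$, the result follows.
\end{proof}

\subsection{Proof of the Variance Inequality}

It remains to verify \eqref{eq:loc} and to bound the sum in Proposition~\ref{prop:energy}. For the Ginibre process the second task is the classical $\bar\partial$-estimate, which Chafa\"{\i} \cite{Ch} also uses to prove a Poincar\'e inequality.

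\begin{proof}[Proof of Theorem~\ref{thm:var}]
1. We use the standard dilation of $K$ to a projection (see \cite{L14}). Let $\kappa_j$ be the non-zero eigenvalues of $\1_WK\1_W$, with orthonormal eigenfunctions $\varphi_j$. Replace $\mE$ by the disjoint union of $W$ and $\mathbb N$, with counting measure on $\mathbb N$. Let $H$ be the closed span of the orthonormal vectors $\sqrt{\kappa_j}\,\varphi_j+\sqrt{1-\kappa_j}\,\1_{\{j\}}$. Then $\1_WP\1_W=\1_WK\1_W$, so $\Phi^H|_W$ has the law of $\Phi|_W$.

Let $u\in H^\perp$ and $S\subset W$. For $h\in L^2(S)$ we have $\|Ph\|^2=\langle h,Kh\rangle$, so $\|Qh\|^2\ge(1-\|K\|)\|h\|^2$. For $\varphi\in H$ it follows that
\[|\langle u,\varphi+h\rangle|\le\|\1_Su\|\,\|h\|\le(1-\|K\|)^{-1/2}\|\1_Su\|\,\|\varphi+h\| .\]
The vectors $\varphi+h$ are dense in the range of $1-Q^S$. So \eqref{eq:loc} holds with $S^+=S$ and $\Gamma u=(1-\|K\|)^{-1/2}u$. Finally, $Q_i(f^{(i)}\Psi_n)=0$, whence $\sum_i\|Q_i(f\Psi_n)\|^2\le D_n$. Apply Proposition~\ref{prop:energy} and \eqref{eq:Dn}.

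2. The Ginibre kernel is the projection onto the space $H$ of those $\varphi\in L^2(\mC^{d/2})$ for which $\varphi e^{\pi|z|^2/2}$ is entire. Consider
\[A_j=\pi^{-1/2}(\bar\partial_j+\pi z_j/2),\qquad\mathcal L=\sum_{j=1}^{d/2}A_j^*A_j .\]
The $A_j$ satisfy the canonical commutation relations, and $\mathcal L$ is the Landau Hamiltonian. Its form domain is $\{u\in L^2:A_ju\in L^2\text{ for all }j\}$, its null space is $H$, and its spectrum is $\{0,1,2,\dots\}$; see \cite{Th}. In particular $Q\le\mathcal L$.

If $\zeta$ is real, bounded and Lipschitz and $\varphi\in H$, then $A_j(\zeta\varphi)=\pi^{-1/2}(\bar\partial_j\zeta)\varphi$. Since $\sum_j|\bar\partial_j\zeta|^2=|\nabla\zeta|^2/4$, we obtain $\|Q(\zeta\varphi)\|^2\le(4\pi)^{-1}\int|\nabla\zeta|^2|\varphi|^2$. Applying this in each variable gives
\[\sum_i\|Q_i(f\Psi_n)\|^2\le\frac1{4\pi}\sE g(\Phi^{H_n})\longrightarrow\frac1{4\pi}\sE g(\Phi_G).\]

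For $u\in H^\perp$ put $y_j=A_j\mathcal L^{-1}u$, so that $\sum_j\|y_j\|^2=\langle u,\mathcal L^{-1}u\rangle\le\|u\|^2$. Given $S$, let $\zeta=\min\{1,\dist(\cdot,S)\}$, $S^+=\{x:\dist(x,S)\le1\}$ and
\[u'=\zeta u-\pi^{-1/2}\sum_j(\partial_j\zeta)\,y_j .\]
For $\varphi\in H$,
\[\langle\zeta u,\varphi\rangle=\sum_j\langle y_j,A_j(\zeta\varphi)\rangle=\pi^{-1/2}\sum_j\langle(\partial_j\zeta)y_j,\varphi\rangle,\]
so $u'\in H^\perp$. Almost everywhere on $S$ both $\zeta$ and $\nabla\zeta$ vanish, and hence so does $u'$. Therefore $\|u-Q^Su\|\le\|u-u'\|$. Furthermore
\[|u-u'|^2\le\1_{S^+}\Bigl(1+\frac1{4\pi}\Bigr)\Bigl(|u|^2+\sum_j|y_j|^2\Bigr).\]
Thus \eqref{eq:loc} holds with $\Gamma u=(1+\frac1{4\pi})^{1/2}(u,y_1,\dots,y_{d/2})$, and $\|\Gamma\|^2\le3$. Proposition~\ref{prop:energy} completes the proof, since $3\sqrt3/(4\pi)<1/2$.
\end{proof}

\section{Sharp Phase Transition in the Boolean Model}\label{sec:sharp}

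Throughout this section the p.p. are periodic and determinantal, and
\[\bar\theta_n=\frac1n\sum_{j=0}^{n-1}\theta_j .\]
The end points of a chain need not belong to the configuration. So any two points on the polygonal line through a chain are themselves joined by a chain. In particular, for $n\ge4$, the event $W_3\lra\partial W_n$ depends only on $\eta|_{W_n}$.

\subsection{Exploring Clusters}

We use the explorations of \cite{DRT}.

\begin{lem}\label{lem:expl}
Let $n\ge4$ and $r>0$. Let $f$ be a bounded measurable function that depends only on the set of radii $s\le r$ for which an $s$-chain joins $W_3$ to $\partial W_n$. Then $f$ has explorations $J_3,\dots,J_n$ in $W=W_n$ such that
\[\frac1{n-2}\sum_{k=3}^n\sP\bigl(\dist(x,J_k(\Phi))\le1\bigr)\le4\bar\theta_n(\Phi,r)\qquad(x\in\mR^d).\]
\end{lem}

\begin{proof}
Let $\mathcal C_k(\eta)$ be the set of points of $\eta|_W$ joined to $\partial W_k$ by an $r$-chain of $\eta|_W$. Let $J_k(\eta)$ be the union of the sets $W\cap(z+W_{1/2})$ over those $z\in\mZ^d$ for which the cube $z+W_{1/2}$ is at distance at most $2r$ from $\partial W_k\cup\mathcal C_k(\eta)$. This set increases with $\eta$.

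Suppose $\eta'$ agrees with $\eta$ on $J_k(\eta)$. Since $\mathcal C_k(\eta)\subset J_k(\eta)$, we have $\mathcal C_k(\eta)\subset\mathcal C_k(\eta')$. Conversely, a point of $\eta'|_W$ within distance $2r$ of $\partial W_k\cup\mathcal C_k(\eta)$ lies in $J_k(\eta)$, hence in $\eta$, and hence in $\mathcal C_k(\eta)$. Induction along chains gives $\mathcal C_k(\eta')=\mathcal C_k(\eta)$, and so $J_k(\eta')=J_k(\eta)$.

Take an $s$-chain from $W_3$ to $\partial W_n$, with $s\le r$, and stop it when its line first reaches $\partial W_n$. The line meets $\partial W_k$, so the inner points of the chain lie in $\mathcal C_k(\eta)$. Thus $\mathcal C_k$ determines $f$, and $J_k$ is an exploration of $f$.

Let $x\in z+W_{1/2}$ with $z\in\mZ^d$. If $\dist(x,J_k)\le1$, then $z+W_3\lra\partial W_k$. By periodicity this has probability at most $\theta_j$, where $j=\bigl|k-\|z\|_\infty\bigr|$. Each $j$ arises from at most two values of $k$, and $\theta_j$ is non-increasing. So the sum over $k$ is at most $2n\bar\theta_n\le4(n-2)\bar\theta_n$.
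\end{proof}

\subsection{A Criterion for Exponential Decay}

Let $\theta_n(t)$ stand for either $\theta_n(\Phi_t,r)$ or $\theta_n(\Phi_G,t)$. In both cases it is non-decreasing in $t$. We shall prove for both that, for $n\ge4$,
\begin{equation}\label{eq:half}
\theta_n(t-h)\le\tfrac12\theta_n(t)\quad\text{whenever}\quad\theta_n(t)\le\tfrac12\ \text{ and }\ 6\,\bar\theta_n(t)^{1/4}\le h<t .
\end{equation}
The next lemma shows that this suffices. Its proof is Menshikov's iteration \cite{Men}, followed by a standard block argument.

\begin{lem}\label{lem:iter}
Suppose that $\theta(t_0)=0$ and that \eqref{eq:half} holds for $t\le t_0$. Then there is exponential decay at every $t\in(0,t_0)$.
\end{lem}

\begin{proof}
Fix $t\in(0,t_0)$. Let $\epsilon_0$ be a negative power of $2$, and put
\[\epsilon_{i+1}=\epsilon_i^{\,d+2},\quad h_i=6(2\epsilon_i)^{1/4},\quad l_i=(d+1)\log_2(1/\epsilon_i),\quad t_{i+1}=t_i-l_ih_i .\]
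Take $\epsilon_0$ so small that $\sum_il_ih_i<t_0-t$. Choose $n_0\ge6$ with $\theta_{n_0}(t_0)\le\epsilon_0$, and put $n_{i+1}=n_i/\epsilon_i$.

We claim that $\theta_{n_i}(t_i)\le\epsilon_i$ for all $i$. If this holds for $i$, then $\bar\theta_{n_{i+1}}(s)\le n_i/n_{i+1}+\epsilon_i=2\epsilon_i$ for all $s\le t_i$. Applying \eqref{eq:half} $l_i$ times with step $h_i$ gives $\theta_{n_{i+1}}(t_{i+1})\le2^{-l_i}\epsilon_i=\epsilon_{i+1}$, as claimed. Since $n_i\le n_0\epsilon_i^{-1/(d+1)}$, we conclude that $n_i^d\,\theta_{n_i}(t)\to0$.

We now work at the parameter $t$. Given $n=n_i$, call $z\in\mZ^d$ bad if $nz+W_n\lra nz+\partial W_{2n}$. This is an increasing event that depends only on the points in $nz+W_{2n}$. Its probability is at most $\beta=(2n+1)^d\theta_n(t)$. Choose $i$ so large that $3^d\beta^{1/5^d}\le1/2$.

Suppose that a chain joins $W_3$ to $\partial W_m$, where $m\ge5n$. Its line is contained in no box $nz+W_{2n}$. So $z$ is bad whenever the line meets $nz+W_{n/2}$. Hence there is a self-avoiding path of $l=\lfloor m/n\rfloor$ bad sites, starting at $0$, with steps of supremum norm one. There are at most $3^{dl}$ possible paths. Each has at least $l/5^d$ sites that are congruent modulo $5$, and the boxes $nz+W_{2n}$ of these sites are disjoint. Negative association (Lemma~\ref{lem:det}) yields
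\[\theta_m(t)\le3^{dl}\beta^{\,l/5^d}\le2^{-\lfloor m/n\rfloor}.\qedhere\]
\end{proof}

\subsection{Varying the Intensity}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Let $n\ge4$ and $0<p<1$, and let $f$ be the indicator of $W_3\lra\partial W_n$. Russo's formula, applied conditionally on $\Phi$, gives
\[\sE\sum_{x\in\Phi_p}\bigl(f(\Phi_p)-f(\Phi_p-\varepsilon_x)\bigr)^2=p\,\theta_n'(p).\]
We may differentiate under the expectation because $\sE\Phi(W_n)<\infty$. The kernel of $\Phi_p$ has norm at most $p$. By Lemma~\ref{lem:expl} and the first part of Theorem~\ref{thm:var},
\begin{equation}\label{eq:diff}
\theta_n'(p)\ge\frac{\sqrt{1-p}}{6\sqrt{\bar\theta_n(p)}}\ \theta_n(p)\bigl(1-\theta_n(p)\bigr).
\end{equation}

1. Suppose $\theta_n(p)\le1/2$ and $0<h<p$. Integrate \eqref{eq:diff}, using monotonicity in the parameter and $\int_{p-h}^p\sqrt{1-s}\,ds\ge\frac23h^{3/2}$. This gives
\[\theta_n(p-h)\le\theta_n(p)\exp\Bigl(-\frac{h^{3/2}}{18\sqrt{\bar\theta_n(p)}}\Bigr).\]
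If $h\ge6\bar\theta_n(p)^{1/4}$, then $h\ge6\bar\theta_n(p)^{1/3}$, and the exponential is at most $\exp(-6^{3/2}/18)<1/2$. So \eqref{eq:half} holds, and Lemma~\ref{lem:iter} applies with any $t_0<p_c$.

2. For $p_c<s<p$, inequality \eqref{eq:diff} implies
\[\bigl(\sqrt{\theta_n}\bigr)'(s)\ge\frac{1-\theta_n(p)}{12}\sqrt{1-s}\,\sqrt{\theta_n(s)/\bar\theta_n(s)} .\]
The last factor tends to $1$, since $\theta(s)>0$. By Fatou's lemma,
\[\sqrt{\theta(p)}\ge\frac{1-\theta(p)}{12}\int_{p_c}^p\sqrt{1-s}\,ds\ge\frac{1-\theta(p)}{18}\sqrt{1-p_c}\,(p-p_c).\]
This proves the bound if $\theta(p)\le1/2$. Otherwise it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:r}]
Suppose exponential decay fails for some $r<r_c(\Phi_p)$. Then $p_c(r)\le p$ by Theorem~\ref{thm:p}. On the other hand, $p_c(s)\ge p$ for all $s<r_c(\Phi_p)$. The function $p_c$ is non-increasing, so it equals $p$ on $[r,r_c(\Phi_p))$. Hence $p=p_c(s)$ for some rational $s$.
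\end{proof}

\subsection{Varying the Radius in the Ginibre Model}

\begin{proof}[Proof of Theorem~\ref{thm:r}]
Let $n\ge4$, and let $R(\eta)$ be the least $s$ for which an $s$-chain of $\eta$ joins $W_3$ to $\partial W_n$. On configurations with a given finite number of points, $2R$ is a minimum of maxima of the functions $|x_i-x_j|$, $\dist(x_i,W_3)$, $\dist(x_i,\partial W_n)$ and a constant. So $R$ is Lipschitz with constant $1/\sqrt2$. For $0<h<r$ put
\[f=\min\{1,(r-R)_+/h\},\qquad g=\frac{\1[R\le r]}{2h^2}.\]
Then $|\nabla f|^2\le g$ almost everywhere. The Cauchy--Schwarz inequality gives $(\sE f)^2\le\theta_n(r)\,\sE f^2$, and $\sE f^2\ge\theta_n(r-h)$. By Lemma~\ref{lem:expl} and the second part of Theorem~\ref{thm:var},
\[\theta_n(r-h)\bigl(1-\theta_n(r)\bigr)\le\Var f(\Phi_G)\le\frac{\sqrt{\bar\theta_n(r)}}{2h^2}\,\theta_n(r).\]
This implies \eqref{eq:half}, and the first statement follows from Lemma~\ref{lem:iter}.

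For the second, let $n\to\infty$ in \eqref{eq:half}. We find that $\theta(t-h)\le\theta(t)/2$ whenever $\theta(t)<1/2$ and $6\theta(t)^{1/4}<h<t$. Let $r>r_c$ with $\theta(r)<1/2$. The steps $h_i=7(2^{-i}\theta(r))^{1/4}$, $i\ge0$, sum to less than $45\theta(r)^{1/4}$. If $r-45\theta(r)^{1/4}$ is positive, taking these steps in turn shows that $\theta$ vanishes there. In either case $r-45\theta(r)^{1/4}\le r_c$.
\end{proof}

\section{A Sub-Poisson Process that Percolates Later than Poisson}\label{sec:ex}

In high dimensions the Poisson model is close to a branching process, and its threshold is governed by the number of neighbours of a point. Repulsion lowers this number. For the Ginibre process the loss is exponentially small in $d$, but it is larger than the error in the known expansion of the Poisson threshold.

Let $Y,Y'$ be independent and uniform in the unit ball of $\mR^d$, and put $\tau_d=\sP(|Y+Y'|\le1)$.

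\begin{proof}[Proof of Theorem~\ref{thm:ex}]
The $dcx$ inequality is Lemma~\ref{lem:subP}. Choose $\rho$ so that the ball of radius $\rho$ has volume
\[V=1+\tau_d+0.8^d .\]
Since $\sqrt{16/27}<0.8$, Lemma~\ref{lem:DH} shows that $r_c(\Phi_{\rm Poi})<\rho/2$ for large $d$. We prove that $C(\Phi_G,\rho/2)$ does not percolate.

Let $Z_n$ count the sequences $x_0,\dots,x_n$ of distinct points of $\Phi_G$ such that $x_0\in[0,1]^d$, $|x_i-x_{i-1}|\le\rho$ and $|x_{i+1}-x_{i-1}|>\rho$ for all relevant $i$. Shortest paths in an infinite cluster satisfy the last two conditions. By stationarity it is thus enough to show that $\sE Z_n\to0$.

The matrix $[K(x_i,x_j)]$ is a Gram matrix of unit vectors. Its determinant is the product of the squared distances from each vector to the span of the earlier ones. Keeping only the preceding vector in each span gives, on the sequences counted by $Z_n$,
\[\det[K(x_i,x_j)]\le\prod_{i=1}^n\bigl(1-e^{-\pi|x_i-x_{i-1}|^2}\bigr)\le\bigl(1-e^{-\pi\rho^2}\bigr)^n .\]
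Let $T$ be the self-adjoint operator with kernel $\1[|y+y'|>1]$ on the unit ball with its uniform probability measure. Integrating over the increments $(x_i-x_{i-1})/\rho$, we obtain
\begin{equation}\label{eq:Z}
\sE Z_n\le V^n\bigl(1-e^{-\pi\rho^2}\bigr)^n\,\|T\|^{n-1}.
\end{equation}

To bound $\|T\|$, let $\psi(y)=\sP(|y+Y'|\le1)$ and $\sigma=\sE\psi(Y)^2\ge\tau_d^2$. The intersection of two unit balls whose centres are $|y|$ apart lies in a ball of radius $(1-|y|^2/4)^{1/2}$. As $s(1-s^2/4)\le3/4$ on $[0,1]$,
\[\sigma\le\int_0^1d\,s^{d-1}(1-s^2/4)^d\,ds\le d\,(3/4)^{d-1}.\]
Let $Y_1,\dots,Y_4$ be independent copies of $Y$, with indices taken modulo $4$. Then $\tr T^4$ is the probability that none of the four events $|Y_i+Y_{i+1}|\le1$ occurs. Bonferroni's inequality gives
\[\|T\|^4\le\tr T^4\le1-4\tau_d+4\sigma+2\tau_d^2\le\exp(-4\tau_d+6\sigma).\]
Hence $\|T\|\le\exp(-\tau_d+2d(3/4)^d)$.

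Finally $V=(\pi\rho^2)^{d/2}/(d/2)!$ lies in $[1,3]$, so $\pi\rho^2\sim d/(2e)$ by Stirling's formula. Since $e^{-1/(2e)}>0.83$, we have $e^{-\pi\rho^2}\ge0.83^d$ for large $d$. For large $d$, therefore,
\[V\bigl(1-e^{-\pi\rho^2}\bigr)\|T\|\le\exp\bigl(0.8^d-0.83^d+2d(3/4)^d\bigr)<1,\]
and \eqref{eq:Z} gives $\sE Z_n\to0$.
\end{proof}

\section{Conclusions and Open Questions}\label{sec:concl}

Determinantal p.p. share with the Poisson p.p. the sharpness of the phase transition in the intensity, whatever the range of their correlations. Their position in the $dcx$ order, however, does not place their threshold below the Poisson one. The following questions are not settled here.

\begin{itemize}
\item Apart from the Ginibre process, we obtain sharpness in the radius only up to the countable exceptional set of Corollary~\ref{cor:r}. Does it hold for every determinantal p.p. that is invariant under all translations of $\mR^d$?
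\item Can $\sqrt\delta$ be replaced by $\delta$ in the first part of Theorem~\ref{thm:var} when $f$ is an indicator? This would give the linear lower bound on $\theta$ known in the independent case.
\item Theorem~\ref{thm:ex} concerns high dimensions only. Is $r_c(\Phi_G)<r_c(\Phi_{\rm Poi})$ in the plane?
\end{itemize}

\section{Appendix}\label{sec:app}

We state here the results quoted above. For the first lemma, and for the construction of determinantal p.p., see \cite{HKPV} and \cite[Section~3]{L14}.

\begin{lem}\label{lem:det}
Let $\Phi$ be determinantal.
\begin{enumerate}
\item For every bBs $B$, the count $\Phi(B)$ has the law of a sum of independent Bernoulli variables.
\item $\Phi$ is negatively associated: bounded increasing functions of its restrictions to two disjoint sets have non-positive covariance. In particular, $\sP(\bigcap_iA_i)\le\prod_i\sP(A_i)$ for increasing events that depend on pairwise disjoint sets.
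\end{enumerate}
\end{lem}

\begin{lem}[\cite{RS}]\label{lem:RS}
Suppose that $(\Phi_1(B_i))_{i\le m}$ is stochastically smaller than $(\Phi_2(B_i))_{i\le m}$ for every finite family of disjoint bBs. Then the two p.p. can be coupled so that $\Phi_1\le\Phi_2$ almost surely.
\end{lem}

The link between negative association and the $dcx$ order of p.p. is due to Last and Szekli \cite{LS19}. We recall the short argument.

\begin{lem}\label{lem:subP}
A determinantal p.p. is $dcx$ smaller than the Poisson p.p. with the same mean measure.
\end{lem}

\begin{proof}
It suffices to compare counts in disjoint bBs \cite{BY09}. These counts are negatively associated. By \cite{CV} they are smaller in the supermodular order, and hence in the $dcx$ order, than independent variables with the same marginals. Each marginal is a sum of independent Bernoulli variables, so it is convexly smaller than the Poisson variable with the same mean. A $dcx$ function is convex in each variable, so the coordinates can be replaced by Poisson variables one at a time.
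\end{proof}

\begin{lem}[Dickson and Heydenreich \cite{DH}, hyper-sphere model]\label{lem:DH}
As $d\to\infty$, the ball of radius $2r_c(\Phi_{\rm Poi})$ in $\mR^d$ has volume
\[1+\tau_d+O\bigl((16/27)^{d/2}\bigr).\]
\end{lem}

\end{document}
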